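\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{bigthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{kor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{asmp}[lem]{Assumption}
\newtheorem{bems}[lem]{Remarks}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\tpi}{\widetilde{\boldsymbol\pi}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
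\newcommand{\Tc}{T_{\mathrm c}}
\newcommand{\Bcl}{B_{\mathrm{cl}}}
\newcommand{\nm}[1]{[\![#1]\!]}
\newcommand{\pv}{|v\rangle\langle v|}

\title{Reentrant Superconductivity and the BCS Phase Diagram\\ in a Homogeneous Magnetic Field of Arbitrary Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nonlinear three-dimensional BCS functional in a homogeneous magnetic field, with no restriction on the field strength or on the positive temperature. At low density we locate the superconducting and the normal phase by one explicit Landau level formula, up to a bounded error in a large parameter and uniformly in the period cell. This proves the reentrant superconductivity predicted by Gruenberg and Gunther and by Te\v{s}anovi\'c, Rasolt and Xing. The critical temperature stays positive as long as there is a Fermi sea, its maximum exceeds the zero-field value by an exponentially large factor, and at a fixed temperature there can be exponentially many superconducting intervals of fields, separated by normal ones. When the chemical potential is at the bottom of a Landau band, we also derive an effective functional that is valid down to zero temperature.
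\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

\subsection{Introduction}

A magnetic field acts on the orbital motion of Cooper pairs and weakens superconductivity. The standard description of this effect within the theory of Bardeen, Cooper and Schrieffer (BCS) \cite{BCS} is semiclassical and due to Helfand and Werthamer \cite{HW}. It gives a critical temperature that decreases with the field and reaches zero at an upper critical field of order $\Tc^2/\mu$, where $\Tc$ is the critical temperature without field and $\mu$ is the chemical potential.

In 1968 Gruenberg and Gunther \cite{GG} argued that this picture is incomplete. Each occupied Landau level carries a one-dimensional Fermi gas with its own Cooper instability, so the critical temperature should oscillate and remain positive. Te\v{s}anovi\'c, Rasolt and Xing \cite{TRX} later predicted that superconductivity becomes strong again when only a few Landau levels are occupied. See \cite{RSK,MAN} and the review \cite{RT} for further developments, and \cite{MC} for dilute rotating Fermi gases. These predictions rest on formal and numerical calculations with contact interactions, mostly for the linearized gap equation.

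The mathematical results concern weak fields. Frank, Hainzl, Seiringer and Solovej derived Ginzburg--Landau theory and the shift of the critical temperature for periodic vector potentials \cite{FHSS1,FHSS2}; for critical points without a field see \cite{FHO}. The homogeneous field was treated in linearized BCS theory by Frank, Hainzl and Langmann \cite{FHL}, and for the full functional by Deuchert, Hainzl and Maier \cite{DHM1}, who extended their analysis to general weak fields in \cite{DHM2}. In the expansions of \cite{FHL,DHM1,DHM2} the spacing of the Landau levels is much smaller than the temperature. They describe the beginning of the phase boundary and do not see Landau quantization. We are not aware of a rigorous result on superconductivity beyond the semiclassical critical field.

In this article we consider the functional of \cite{DHM1} for all fields and temperatures. Our main result determines its phase diagram at low density. It shows that the phase boundary is far from monotone, and it yields the asymptotics of the critical temperature at the peaks and in the valleys of its oscillations. The normal phases are established for the nonlinear functional: there the normal state is the unique global minimizer. Our second result gives the free energy and the Cooper pair wave function inside the reentrant phases. The third shows that reentrance is not special to low density.

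\subsection{Gauge-periodic samples}

Let $\mathbf B=Be_3$ with $B>0$, and put $\mathbf A(x)=\frac12\mathbf B\wedge x$, $\bpi=-\ii\nabla+\mathbf A$ and $h=\bpi^2-\mu$ with $\mu>0$. The Landau bands of $h$ are
\[
E_m(k)=k^2-\nu_m,\qquad \nu_m=\mu-(2m+1)B,\qquad m\in\mathbb N_0,\ k\in\R .
\]
We fix a lattice $\cL=\cL_\perp\times \ell_3\mathbb Z$ such that the flux through a cell of $\cL_\perp\subset\R^2$ lies in $2\pi\mathbb N$, and call it a compatible lattice. The choice in \cite{DHM1} is $\sqrt{2\pi/B}\,\mathbb Z^3$. The magnetic translations are $(U_yf)(x)=\e^{\frac\ii2\mathbf B\cdot(y\wedge x)}f(x+y)$. We write $\Tr$ for the trace per unit volume, and integrals over a cell of $\cL$ are always divided by its volume.

\subsection{The BCS functional}

A state is an operator
\[
\Gamma=\begin{pmatrix}\gamma&\alpha\\ \overline\alpha&1-\overline\gamma\end{pmatrix},\qquad 0\le\Gamma\le1,
\]
on $L^2(\R^3)\oplus L^2(\R^3)$ that commutes with $U_y\oplus\overline{U_y}$ for $y\in\cL$ and satisfies $\Tr[(1+\bpi^2)\gamma]<\infty$. The bar denotes complex conjugation of kernels. The Cooper pair wave function $\alpha(x,y)$ is symmetric and $\alpha\alpha^*\le\gamma(1-\gamma)$. We also write it as $\alpha(X,r)$, with $X=(x+y)/2$ and $r=x-y$. For $T\ge0$ the BCS functional is
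\[
\cF(\Gamma)=\Tr[h\gamma]+T\Tr[\Gamma\ln\Gamma]-\int_{\R^3/\cL}\dd X\int_{\R^3}\dd r\;V(r)|\alpha(X,r)|^2 .
\]

\begin{asmp}\label{A1}
The potential $V$ is nonnegative, radial, bounded, compactly supported, and not zero almost everywhere.
\end{asmp}

The normal state $\Gamma_0$ has $\alpha=0$ and $\gamma=(1+\e^{h/T})^{-1}$, or $\gamma=\one(h<0)$ if $T=0$. Let
\[
F(B,T)=\inf_\Gamma\cF(\Gamma)-\cF(\Gamma_0).
\]
The system is \emph{superconducting} if $F(B,T)<0$, and \emph{normal} if $\Gamma_0$ is the only minimizer. We define
\begin{align*}
\Tc^-(B)&=\sup\{T_1\ge0:\text{the system is superconducting for all }0<T<T_1\},\\
\Tc^+(B)&=\inf\{T_1\ge0:\text{the system is normal for all }T>T_1\}.
\end{align*}
Clearly $\Tc^-\le\Tc^+$. A statement about $\Tc(B)$ is meant to hold for both numbers.

\subsection{The low-density regime}

Put $v=V^{1/2}$, and let $\cB$ be the operator on $L^2(\R^3)$ with kernel $v(r)v(r')/(4\pi|r-r'|)$. The next assumption excludes two-body bound states and resonances.

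\begin{asmp}\label{A2}
We have $\Vert\cB\Vert<1$.
\end{asmp}

Let $\varphi$ be the zero-energy scattering solution, so that $v\varphi=(1-\cB)^{-1}v$. It is radial, positive and bounded. With the scattering length $a<0$,
\begin{equation}\label{g}
g:=4\pi|a|=\int V\varphi=\langle v,(1-\cB)^{-1}v\rangle,\qquad \int V\varphi^2=g+\langle v\varphi,\cB v\varphi\rangle .
\end{equation}
Low density means $\mu\to0$ at fixed $V$. The large parameter is
\[
\kappa=\frac{\pi}{2|a|\sqrt\mu}.
\]
Hainzl and Seiringer \cite{HS} proved that the critical temperature $\Tc^0$ of the translation-invariant functional without field satisfies $\Tc^0=(\frac8\pi\e^{\gamma_{\mathrm E}-2}+o(1))\,\mu\,\e^{-\kappa}$, where $\gamma_{\mathrm E}$ is Euler's constant. The semiclassical critical field is therefore of the order $\Bcl:=\mu\,\e^{-2\kappa}$.

Let $K_T(E)=E/\tanh(E/2T)$ and $K_0(E)=|E|$, and put
\[
c_m=\binom{2m}{m}4^{-m},\qquad I(y)=\int_\R\frac{\dd k}{K_1(k^2-y)},\qquad I_*=\max_{y\in\R}I(y).
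\]
We have $c_m\sim(\pi m)^{-1/2}$. The function $I$ is continuous and positive, $I(y)\le\pi|y|^{-1/2}$ for $y<0$, and $I(y)=y^{-1/2}(2\ln y+O(1))$ as $y\to\infty$.

For $0<B\le2\mu$ and $T>0$ let $n=\lfloor\mu/2B\rfloor$. Then $-B\le\nu_n<B$, that is, $n$ labels the band whose bottom is closest to $\mu$. The phase diagram is described by $\Lambda=\Lambda_0+\Lambda_1+\Lambda_2$, where
\begin{equation}\label{Lambda}
\begin{gathered}
\Lambda_0(B,T)=\ln\frac{\mu}{T+\sqrt{\mu B}},\qquad
\Lambda_1(B,T)=\frac{B}{2\sqrt\mu}\ln\Bigl(1+\frac BT\Bigr)\sum_{m<n}\frac{c_m}{\sqrt{\nu_m}},\\
\Lambda_2(B,T)=\frac{c_nB}{4\sqrt{\mu T}}\,I\Bigl(\frac{\nu_n}T\Bigr).
\end{gathered}
\end{equation}
The first term is the Cooper logarithm, cut off semiclassically by the field. The second comes from pairing within the occupied bands, and the third from the nearest band edge. The function $\Lambda$ is decreasing in $T$.

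\subsection{The Landau level functional}

Fix $n\in\mathbb N_0$, $t\ge0$, $\nu\in\R$ and a lattice $\cL_1$ compatible with $B=1$. In this subsection we work in the plane with $B=1$, and traces and norms are taken per unit area. Let $P_n$ project onto the $n$-th Landau level in $L^2(\R^2)$. Let $\mathcal X_n$ be the finite-dimensional space of functions $\psi$ that lie in the Landau levels $0,\dots,2n$ of $(-\ii\nabla+2\mathbf A)^2$ and satisfy $\psi(X)=\e^{\ii e_3\cdot(y\wedge X)}\psi(X+y)$ for $y\in\cL_{1,\perp}$. Regarding $\psi$ as a multiplication operator, we put $A_\psi=P_n\psi\overline{P_n}$ and
\begin{equation}\label{E}
\cE(\psi)=\Vert\psi\Vert_2^2-4\pi\Tr\Phi(A_\psi A_\psi^*),\qquad
\Phi(x)=\int_0^x\dd y\int_\R\frac{\dd k}{K_t\bigl(\sqrt{(k^2-\nu)^2+y}\,\bigr)} .
\end{equation}
The function $\Phi$ is concave and $\Phi(x)=O(x^{3/4})$ at infinity. Hence $\cE$ is continuous and coercive on $\mathcal X_n$, and it has minimizers.

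\subsection{Main results}

Our first result describes the phase diagram.

\begin{bigthm}\label{T1}
Let Assumptions \ref{A1} and \ref{A2} hold. There are $\mu_0,C_0>0$, depending only on $V$, such that the following holds for $0<\mu\le\mu_0$, all $B>0$, all $T>0$ and every compatible lattice.
\begin{enumerate}[(a)]
\item If $B\le2\mu$ and $\Lambda(B,T)\ge\kappa+C_0$, the system is superconducting.
\item If $B\le2\mu$ and $\Lambda(B,T)\le\kappa-C_0$, or if $B\ge2\mu$, the system is normal.
\end{enumerate}
\end{bigthm}

Changing $\kappa$ by a bounded amount is the same as changing $\Tc^0$ by a bounded factor. This precision suffices for the following asymptotic formulas.

\begin{kor}\label{C1}
Let Assumptions \ref{A1} and \ref{A2} hold and let $\mu\to0$. In (a) and (b) the integer $n$ may depend on $\mu$.
\begin{enumerate}[(a)]
\item \emph{Peaks.} If $B=\mu/(2n+1)$ and $B/\Bcl\to\infty$, then
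\[
\Tc(B)=(1+o(1))\,\frac{I(0)^2c_n^2B^2}{4\mu\ln^2(B/\Bcl)} .
\]
\item \emph{Valleys.} If $B=\mu/(2n)$, $n\to\infty$ and $B/\Bcl\to\infty$, then
\[
\ln\frac B{\Tc(B)}=(1+o(1))\sqrt{\frac{2\mu}{\pi B}}\;\ln\frac B{\Bcl}.
\]
\item \emph{Finitely many bands.} If $b=B/\mu\in(0,1)$ is fixed and $1/b$ is not an odd integer, then
\[
\ln\frac\mu{\Tc(B)}=\frac\kappa{\Sigma(b)}+O(1),\qquad \Sigma(b)=\frac b2\sum_{(2m+1)b<1}\frac{c_m}{\sqrt{1-(2m+1)b}} .
\]
\item \emph{The largest critical temperature.} We have $\sup_{B>0}\Tc(B)=(1+o(1))\bigl(I_*a\mu/2\pi\bigr)^2$.
\item \emph{Reentrance.} Fix $0<s<6$ and $0<\varepsilon<1$. Let $\ln(\mu/T)=(s+o(1))\kappa$ and
\[
n_*=\Bigl(\frac{I_*^2\,\mu}{64\pi(1-s/6)^2\kappa^2\,T}\Bigr)^{1/3}.
\]
There are constants $n_0$ and $C$ such that the following holds for small $\mu$. For each integer $n$ with $n_0\le n\le(1-\varepsilon)n_*$, the system is normal at both endpoints of $[\frac\mu{2n+2},\frac\mu{2n}]$ and superconducting at some field in this interval. It is normal for $C\Bcl\le B\le\mu/(2(1+\varepsilon)n_*)$.
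\end{enumerate}
\end{kor}

Our second result concerns the interior of the $n$-th reentrant phase.

\begin{bigthm}\label{T2}
Let Assumptions \ref{A1} and \ref{A2} hold, and fix $n,t,\nu,\cL_1$ as in \eqref{E}. Put
\[
\theta=\Bigl(\frac{aB}{2\pi}\Bigr)^2,\qquad \mu=(2n+1)B+\nu\theta,\qquad T=t\theta,\qquad \cL=B^{-1/2}\cL_1 .
\]
Then, as $B\to0$,
\begin{equation}\label{FE}
F(B,T)=\frac{\theta^2}{4g}\Bigl(\min_{\mathcal X_n}\cE+o(1)\Bigr).
\end{equation}
If $\cF(\Gamma)-\cF(\Gamma_0)\le F(B,T)+o(\theta^2)$, there is a minimizer $\psi$ of $\cE$, possibly depending on $B$, such that
\begin{equation}\label{structure}
\int_{\R^3/\cL}\dd X\int_{\R^3}\dd r\;V(r)\Bigl|\alpha(X,r)-\frac\theta{2g}\,\varphi(r)\,\psi(\sqrt BX_\perp)\Bigr|^2=o(\theta^2).
\end{equation}
\end{bigthm}

The last result needs neither low density nor Assumption \ref{A2}.

\begin{bigthm}\label{T3}
Let $V$ satisfy Assumption \ref{A1}, fix $0<B\le\mu$, and consider the potential $\lambda V$.
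\begin{enumerate}[(a)]
\item For every $\lambda>0$ there is $T_1>0$ such that the system is superconducting for $0\le T<T_1$.
\item There are $c,C>0$ such that for small $\lambda$ we have $c\lambda^2\le\Tc(B)\le C\lambda^2$ if $\mu/B$ is an odd integer, and $\e^{-C/\lambda}\le\Tc(B)\le\e^{-c/\lambda}$ otherwise.
\end{enumerate}
\end{bigthm}

\begin{bems}
\begin{enumerate}[(a)]
\item The normal Fermi sea is empty for $B\ge\mu$. Theorem \ref{T3} therefore says that at $T=0$ the field does not destroy superconductivity before it has emptied the Fermi sea.

\item The field can raise the critical temperature. By Corollary \ref{C1}(c), $\Tc(B)/\Tc^0$ is exponentially large in $\kappa$ for each $b\in(2\sqrt2-2,1)$. At $T=\Tc^0$, part (e) gives at least $\e^{\kappa/3+o(\kappa)}$ superconducting intervals of fields. In particular, the smallness of $B$ cannot be dropped from \cite[Theorem 2(b)]{DHM1}.

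\item Oscillation laws of the type in Corollary \ref{C1}(a),(b) go back to \cite{GG}. The exponent in (c) agrees with the one computed in \cite[Eqs.~(2),(3)]{MC}.

\item For $t>0$ we have $\min\cE<0$ exactly when $c_nt^{-1/2}I(\nu/t)>1$. This follows from the concavity of $\Phi$, Eq.~\eqref{JGJ} and Lemma \ref{Lw}. For $n=0$ a nonzero minimizer is a theta function, with two zeros per flux $2\pi$ counted with multiplicity. The superconducting state then contains a periodic array of vortex lines. We do not determine their arrangement.

\item We do not identify $C_0$, and we do not prove $\Tc^-=\Tc^+$. For $B\lesssim\Bcl$, Theorem \ref{T1} gives the phase boundary only up to constant factors, so it does not contain the Helfand--Werthamer curve or the shift computed in \cite{DHM1}.

\item As in \cite{DHM1}, the model has no Zeeman term, impurities, response field, or direct and exchange terms. These matter in metals. Beyond BCS theory, density waves are expected to compete with pairing in strong fields \cite{MC}.
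\end{enumerate}
\end{bems}

\subsection{Organization of the paper and strategy of proof}

Section \ref{S2} reduces Theorem \ref{T1} to estimates on two operators $L_T$ and $M_T$. The first decides local stability of the normal state, and the second gives a sufficient condition for global stability. They differ, but we show that the difference only affects $C_0$.

Section \ref{S3} contains the estimates that replace the weak-field expansion of \cite{FHL,DHM1}. At energies above $\tau\approx T+\sqrt{\mu B}$ only the sum of the two one-particle energies matters, which leads to a one-body problem. Energies between $B$ and $\tau$ contribute a bounded amount to $\Lambda$. At energies below $B$ the momentum along the field determines the Landau level. A pointwise inequality for pair amplitudes and the Cauchy--Schwarz inequality then bound all pairing channels by the one with the center of mass in its lowest state. We use the change to center-of-mass Landau levels known from \cite{MAN}, and extract the scattering length by a rank-one expansion as in \cite{HS}.

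Theorem \ref{T1} is proved in Sections \ref{S4} and \ref{S5}, Corollary \ref{C1} and Theorem \ref{T3} in Section \ref{S6}, and Theorem \ref{T2} in Section \ref{S7}. The inequality for pair amplitudes is proved in the appendix.

In Sections \ref{S2}--\ref{S5} we assume $\mu\le\mu_1$ for an arbitrary fixed $\mu_1$. The constants $c,C>0$ in these sections depend only on $V$ and $\mu_1$.

\section{Preliminaries}\label{S2}

\subsection{Two-particle operators}

Let $L^2_{\mathrm{mag}}$ consist of the locally square-integrable functions with $\Psi(X)=\e^{\ii\mathbf B\cdot(y\wedge X)}\Psi(X+y)$ for $y\in\cL$. Cooper pair wave functions lie in $\cH=L^2_{\mathrm{mag}}\otimes L^2(\R^3)$, and $\Vert\alpha\Vert^2=\Tr[\alpha\alpha^*]$. We impose no symmetry on the elements of $\cH$. Subscripts $x,y$ indicate the particle on which an operator acts, so $h_x\alpha=h\alpha$ and $h_y\alpha=\alpha\overline h$. Functions of $r$, as well as $\cB$ and $\pv$, act on the second factor.

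The center-of-mass and relative momenta
\[
\Pi=\bpi_x+\bpi_y=-\ii\nabla_X+2\mathbf A(X),\qquad \tpi=\tfrac12(\bpi_x-\bpi_y)=-\ii\nabla_r+\tfrac12\mathbf A(r)
\]
commute with each other. Let $\mathfrak a_x=(\bpi_x^{(1)}-\ii\bpi_x^{(2)})/\sqrt{2B}$, $n_x=\mathfrak a_x^*\mathfrak a_x$ and $k_x=\bpi_x^{(3)}$, and likewise for $y$. Then $h_x=E_{n_x}(k_x)$. The ladder operators of $\Pi$ and $\tpi$ are
\[
\mathfrak c=(\mathfrak a_x+\mathfrak a_y)/\sqrt2,\qquad \mathfrak d=(\mathfrak a_x-\mathfrak a_y)/\sqrt2 .
\]
With $N=\mathfrak c^*\mathfrak c$, $N'=\mathfrak d^*\mathfrak d$, $p=k_x+k_y$ and $k=(k_x-k_y)/2$ we have $\Pi^2=2B(2N+1)+p^2$ and $\tpi^2=\frac B2(2N'+1)+k^2$. Moreover,
\begin{equation}\label{Heta}
H:=\frac{h_x+h_y}2=\frac{\Pi^2}4+\tpi^2-\mu,\qquad \eta:=\frac{h_x-h_y}2=B(\mathfrak c^*\mathfrak d+\mathfrak d^*\mathfrak c)+pk .
\end{equation}
Finally, we define
\[
L_T=\frac{\tanh(h_x/2T)+\tanh(h_y/2T)}{h_x+h_y},\qquad M_T=\frac2{K_T(h_x)+K_T(h_y)} .
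\]
Both are nonnegative. Since $K_T(E)\ge\max\{|E|,2T\}$,
\begin{equation}\label{Mbound}
M_T\le\frac2{|h_x|+|h_y|}\le\frac1{|H|},\qquad M_T\le\frac1{2T}.
\end{equation}

\subsection{The free energy without interaction}

We write $\cF(\Gamma)-\cF(\Gamma_0)=\cD(\Gamma)-\Vert v\alpha\Vert^2$. The functional $\cD$ is convex and nonnegative. For $T>0$ it is a multiple of the relative entropy and vanishes only at $\Gamma_0$.

If $P$ is a gauge-periodic projection commuting with $h$, a \emph{$P$-state} is a state that commutes with $P\oplus\overline P$ and agrees with $\Gamma_0$ on its kernel.

\begin{lem}\label{Lfree}
\begin{enumerate}[(a)]
\item For $T\ge0$ we have $\cD(\Gamma)\ge\Tr[K_T(h)\alpha\alpha^*]=\langle\alpha,M_T^{-1}\alpha\rangle$.
\item Let $T>0$ and $\Delta=\Psi\otimes f$, where $\Psi\in L^2_{\mathrm{mag}}$ is smooth and $f$ is real, even, bounded and compactly supported. As $s\to0$,
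\[
\inf_\Gamma\bigl(\cD(\Gamma)+s\re\langle\Delta,\alpha\rangle\bigr)\le-\tfrac{s^2}4\langle\Delta,L_T\Delta\rangle+o(s^2).
\]
\item Let $T\ge0$, and let $P$ project onto the momenta $k\in S$ in one Landau band, where $S=-S$ is bounded. Let $\Delta=P\Delta\overline P\in\cH$ be a bounded operator with symmetric kernel that commutes with translations along $e_3$. The minimum of $\cD(\Gamma)+\re\langle\Delta,\alpha\rangle$ over $P$-states is attained and equals
\[
-\frac14\int_0^1\dd s\;\Tr\frac{\Delta\Delta^*}{K_T(\sqrt{h^2+s\Delta\Delta^*})} .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $T>0$, part (a) is the relative entropy inequality \cite[Lemma 1]{FHSS1} in the form \cite[Lemma 5.3]{DHM1}. Its use for upper bounds on critical temperatures is discussed in \cite{Roos}. For $T=0$ we have $\cD(\Gamma)=\Tr[h_+\gamma+h_-(1-\gamma)]\ge\Tr[|h|\gamma(1-\gamma)]$, which gives the claim.

For (b) one inserts the Gibbs state of $H_{s\Delta}$, where
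\[
H_\Delta=\begin{pmatrix}h&\Delta\\ \overline\Delta&-\overline h\end{pmatrix}.
\]
The admissibility of this state and the expansion of its free energy are \cite[Lemmas 3.1 and 4.2]{DHM1}. The proofs of the quoted lemmas work for any $B$, any compatible lattice and any such $f$.

In (c) all traces are finite. By the Gibbs variational principle the minimum equals $-\frac T2\Tr[\ln\cosh(H_\Delta/2T)-\ln\cosh(H_0/2T)]$, with the trace taken on the range of $P\oplus\overline P$. For $T=0$ it equals $-\frac14\Tr[|H_\Delta|-|H_0|]$. Since $h\Delta=\Delta\overline h$, the operator $H_\Delta^2$ is the direct sum of $h^2+\Delta\Delta^*$ and its complex conjugate, and $h$ commutes with $\Delta\Delta^*$. It remains to note that the derivative of $T\ln\cosh(\sqrt y/2T)$ is $1/(4K_T(\sqrt y))$.
\end{proof}

By part (a) we have $\Vert v\alpha\Vert^2\le\Vert vM_Tv\Vert\,\cD(\Gamma)$. Hence, for $T>0$,
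\begin{equation}\label{normalcrit}
\Vert vM_Tv\Vert<1\quad\text{implies that the system is normal.}
\end{equation}

\section{Estimates on Birman--Schwinger Operators}\label{S3}

\subsection{Functions of the relative momentum}

The operator $\tpi^2$ on $L^2(\R^3)$ is a Landau Hamiltonian with field $B/2$. Its integrated density of states is $\cN(e)=\frac B{4\pi^2}\sum_{j\ge0}(e-(j+\frac12)B)_+^{1/2}$. Comparing this monotone sum with an integral gives
\begin{equation}\label{IDS}
\Bigl|\cN(e)-\frac{e^{3/2}}{6\pi^2}\Bigr|\le CB\sqrt e,\qquad e\ge0 .
\end{equation}
For $f\ge0$ put $\cN[f]=\int f\,\dd\cN$. The kernel of $f(\tpi^2)$ equals $\cN[f]$ on the diagonal, so it is bounded by $\cN[f]$ everywhere.

\begin{lem}\label{Lone}
Let $R=\max\{\tpi^2-\mu,\mu\}^{-1}$. For all $B>0$ we have $\Vert vRv\Vert\le\Vert\cB\Vert+C\sqrt\mu$. For $B\le2\mu$ the following holds.
\begin{enumerate}[(a)]
\item For $z>0$ we have $\Vert v(\tpi^2+z)^{-1}v-\cB\Vert\le C\sqrt{z+B}$. Moreover, $vRv\le\cB+C\sqrt\mu$.
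\item If $f\ge0$ is supported in $[0,5\mu]$ and has total variation $\operatorname{Var}f$ on $\R$, then
\begin{gather*}
\bigl\Vert vf(\tpi^2)v-\cN[f]\,\pv\bigr\Vert\le C\sqrt\mu\,\cN[f],\\
\Bigl|\cN[f]-\frac1{4\pi^2}\int f(e)\sqrt e\,\dd e\Bigr|\le CB\sqrt\mu\operatorname{Var}f .
\end{gather*}
\end{enumerate}
\end{lem}

\begin{proof}
By Mehler's formula, the kernel of $\e^{-t\tpi^2}$ is the free heat kernel times the phase $\e^{\frac\ii4\mathbf B\cdot(r\wedge r')}$ times
\[
\frac{Bt/2}{\sinh(Bt/2)}\exp\Bigl(-\frac14\Bigl(\frac B2\coth\frac{Bt}2-\frac1t\Bigr)|r_\perp-r'_\perp|^2\Bigr).
\]
This factor lies between $\e^{-Bt/2-B|r-r'|^2/8}$ and $1$. The kernel of $(\tpi^2+z)^{-1}$ is therefore the same phase times a function between
\[
\frac{\e^{-B|r-r'|^2/8-\sqrt{z+B/2}\,|r-r'|}}{4\pi|r-r'|}\qquad\text{and}\qquad\frac1{4\pi|r-r'|}.
\]
The phase differs from $1$ by at most $B|r||r-r'|$. Since $V$ has compact support, this proves the first claim in (a). It also shows $\Vert v(\tpi^2+\mu)^{-1}v\Vert\le\Vert\cB\Vert$ for all $B$. In the same way, the kernel of $(\tpi^2+\mu)^{-2}$ is bounded by $(8\pi\sqrt\mu)^{-1}$. Both claims about $R$ now follow from $R\le(\tpi^2+\mu)^{-1}+6\mu(\tpi^2+\mu)^{-2}$.

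For (b) let $u=f(\tpi^2)^{1/2}u_0$ with $\Vert u_0\Vert=1$. Then $|u(r)|^2\le\cN[f]$. The diagonal of the kernel of $\sum_i\tpi^{(i)}f(\tpi^2)\tpi^{(i)}$ is constant by magnetic translation invariance. By cyclicity of the trace it equals $\int ef\,\dd\cN$. Hence $|\tpi u(r)|^2\le5\mu\cN[f]$. Since $r\cdot\mathbf A(r)=0$, integration along the segment from $0$ to $r$ gives $|u(r)-u(0)|\le|r|(5\mu\cN[f])^{1/2}$. Thus $vf(\tpi^2)^{1/2}$ differs from the rank-one map $u_0\mapsto u(0)v$ by at most $C(\mu\cN[f])^{1/2}$ in norm. Multiplying by the adjoint gives the first bound. The second follows from \eqref{IDS} by integration by parts.
\end{proof}

\subsection{Pairs of Landau levels}

Let $w(n,m;N)$ be the probability that the state with $n_x=n$ and $n_y=m$ has center-of-mass Landau index $N$. In other words, it is the squared overlap of the normalized vectors proportional to
\[
(\mathfrak a_x^*)^n(\mathfrak a_y^*)^m|0\rangle\qquad\text{and}\qquad(\mathfrak c^*)^N(\mathfrak d^*)^{n+m-N}|0\rangle .
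\]
It vanishes for $N>n+m$, and the binomial theorem gives $w(n,n;0)=c_n$.

\begin{lem}\label{Lw}
For all $n,m,N\in\mathbb N_0$ we have $w(n,m;N)\le\sqrt{c_nc_m}$.
\end{lem}

The proof is in Appendix \ref{App}. A \emph{multiplier} is a bounded nonnegative Borel function $G$ of the commuting operators $n_x,k_x,n_y,k_y$. We define the monotone and subadditive quantity
\[
\nm G=\sup_{p\in\R}\frac B{8\pi^2}\sum_{n,m}\sqrt{c_nc_m}\int_\R\dd k\;G\bigl(n,\tfrac p2+k,m,\tfrac p2-k\bigr).
\]
Let $J\alpha=\alpha(\,\cdot\,,0)\in L^2_{\mathrm{mag}}$. If $G$ has compact support, then $JGJ^*$ is the function of $N$ and $p$ given by
\begin{equation}\label{JGJ}
JGJ^*=\frac B{8\pi^2}\sum_{n,m}w(n,m;N)\int_\R\dd k\;G\bigl(n,\tfrac p2+k,m,\tfrac p2-k\bigr).
\end{equation}
To see this, expand $G$ in the eigenbasis of $N$ and $N'$. The ladder operator $|N_1'\rangle\langle N_2'|$, acting on $L^2(\R^2)$, has the kernel $\frac B{4\pi}\delta_{N_1'N_2'}$ at $r_\perp=r_\perp'=0$. The $k$-integral carries a factor $1/2\pi$. Since $G$ conserves $N+N'=n_x+n_y$, only terms diagonal in $N$ remain.

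\begin{lem}\label{Lcontact}
Let $B\le2\mu$, and let $G$ be a multiplier that vanishes unless $h_x,h_y\le8\mu$. Then
\begin{equation}\label{contact1}
\Vert JG^{1/2}\Vert^2\le\nm G,\qquad \bigl\Vert vG^{1/2}\beta-(JG^{1/2}\beta)\otimes v\bigr\Vert^2\le C\mu\nm G\,\Vert\beta\Vert^2
\end{equation}
for $\beta\in\cH$. Consequently,
\begin{equation}\label{contact2}
\bigl\Vert vGv-JGJ^*\otimes\pv\bigr\Vert\le C\sqrt\mu\,\nm G,\qquad\Vert vGv\Vert\le C\nm G .
\end{equation}
\end{lem}

\begin{proof}
The first bound follows from \eqref{JGJ} and Lemma \ref{Lw}, and it holds for every compactly supported multiplier.

For $r\in\R^3$ and $\alpha=G^{1/2}\beta$ we have
\[
\alpha(\,\cdot\,,r)=J\e^{\ii r\cdot\tpi}\alpha=\sum_{j\ge0}\frac1{j!}\,J(\ii r\cdot\tpi)^j\alpha .
\]
Here $r$ is a fixed vector. The series may be used because $\alpha$ has bounded energy, so that the exponential series converges in the graph norm of $\tpi^2$, in which $J$ is bounded.

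The operator $r\cdot\tpi$ is a linear combination of $k$, $\sqrt B\mathfrak a_x$, $\sqrt B\mathfrak a_y$, $\sqrt B\mathfrak a_x^*$ and $\sqrt B\mathfrak a_y^*$, with coefficients bounded by $|r|$. Let $W$ be a product of $j$ of these five operators. Then $WGW^*$ is again a multiplier. It arises from $G$ by shifting $(n,m)$ by at most $j$ steps and multiplying by at most $(C\mu(j+1))^j$, because $Bn$, $Bm$ and $k^2$ are bounded by $C\mu$ on the support of $G$. Since $\frac12\le c_{n+1}/c_n\le1$, we obtain
\[
\Vert JWG^{1/2}\Vert^2\le\nm{WGW^*}\le(C\mu(j+1))^j\nm G .
\]
For $r$ in the support of $V$ it follows that
\[
\Vert\alpha(\,\cdot\,,r)-J\alpha\Vert\le\sum_{j\ge1}\frac{(C\mu(j+1))^{j/2}}{j!}\nm G^{1/2}\Vert\beta\Vert\le C\sqrt\mu\,\nm G^{1/2}\Vert\beta\Vert .
\]
This proves \eqref{contact1}. Multiplying by adjoints gives \eqref{contact2}.
\end{proof}

\subsection{The effective susceptibility}

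Let $B\le2\mu$ and $0<T\le\mu$. We put
\begin{equation}\label{defs}
\begin{gathered}
\tau=T+2\sqrt{\mu B}\in[B,4\mu],\qquad \ell=\ln\frac{4\mu}\tau,\qquad \varrho=\frac{\sqrt\mu}{2\pi^2},\\
q=\frac B{8\pi^2}\sum_mc_m\int_{|E_m(k)|<B}\frac{\dd k}{K_T(E_m(k))},\qquad \chi=\varrho\ell+q .
\end{gathered}
\end{equation}
Note that $g\varrho=1/\kappa$. We abbreviate $\mathsf m=\max\{|h_x|,|h_y|\}$.

\begin{lem}\label{Lchi}
We have $|\chi-\varrho\Lambda|\le C\varrho$ and $\nm{K_T(h_x)^{-1/2}K_T(h_y)^{-1/2}\one(\mathsf m<B)}\le q$.
\end{lem}

\begin{proof}
Clearly $\ell=\Lambda_0+O(1)$. Let $n=\lfloor\mu/2B\rfloor$. The bands $m>n$ do not contribute to $q$. For $m=n$, extending the integral to $\R$ changes it by $O(B^{-1/2})$, and the extended integral is $T^{-1/2}I(\nu_n/T)$. For $m<n$ we have $\nu_m\ge B$, and the integral equals
\[
\int_{-B}^B\frac{\dd E}{\sqrt{\nu_m+E}\;K_T(E)}=\frac{2\ln(1+B/T)+O(1)}{\sqrt{\nu_m}} .
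\]
Here we used $|(\nu_m+E)^{-1/2}-\nu_m^{-1/2}|\le|E|\,\nu_m^{-1}(\nu_m+E)^{-1/2}$. Since $\nu_m=2(n-m)B+\nu_n$ with $|\nu_n|\le B$, a Riemann sum for $\int_0^1(x(1-x))^{-1/2}\dd x=\pi$ gives
\begin{equation}\label{sum}
\sqrt B\sum_{m<n}\frac{c_m}{\sqrt{\nu_m}}\le C,\qquad \sqrt B\sum_{m<n}\frac{c_m}{\sqrt{\nu_m}}\to\sqrt{\frac\pi2}\quad\text{as }n\to\infty .
\end{equation}
Thus $q/\varrho=\Lambda_1+\Lambda_2+O(\sqrt{B/\mu})$, which proves the first claim.

For the second claim let $\omega(k)=\sum_m(c_m/K_T(E_m(k)))^{1/2}\,\one(|E_m(k)|<B)$. The bands are spaced by $2B$, so at most one term is nonzero for each $k$. Hence $q=\frac B{8\pi^2}\int\omega^2$. The claim follows from $\int\omega(\frac p2+k)\omega(\frac p2-k)\,\dd k\le\int\omega^2$.
\end{proof}

\section{Trial States and Proof of Theorem \ref{T1}(a)}\label{S4}

Let $\Psi\in L^2_{\mathrm{mag}}$ be normalized with $N\Psi=0$ and $p\Psi=0$. Such functions exist for every compatible lattice. We use the gap function $\Delta=\Psi\otimes V\varphi$.

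\begin{prop}\label{PL}
Let Assumptions \ref{A1} and \ref{A2} hold. For small $\mu$, $B\le2\mu$ and $0<T\le\mu$,
\[
\langle\Delta,L_T\Delta\rangle\ge\langle v\varphi,\cB v\varphi\rangle+g^2\chi-C\sqrt\mu\,(1+\chi).
\]
\end{prop}

\begin{proof}
We have $L_T=(\tanh\frac{H+\eta}{2T}+\tanh\frac{H-\eta}{2T})/2H$. Where $|\eta|\le|H|/2$, this is at least $\tanh(|H|/4T)/|H|\ge(1-CT^2/H^2)/|H|$. Elsewhere $L_T\ge0\ge(1-4\eta^2/H^2)/|H|$. Put
\[
f(\xi)=\frac{\one(|\xi|\ge\tau)}{|\xi|},\qquad \sigma(\xi)=\max\{|\xi|,\tau\}^{-3},\qquad G=\frac{\one(h_x=h_y,\ |h_x|<B)}{K_T(h_x)} .
\]
On the support of $G$ we have $L_T=G$ and $|H|<\tau$. Therefore
\begin{equation}\label{Llower}
L_T\ge G+f(H)-C(T^2+\eta^2)\sigma(H).
\end{equation}
We estimate the three terms separately.

\emph{Step 1.} At $p=0$ the condition $h_x=h_y$ means $n_x=n_y$. Hence \eqref{JGJ} gives $JGJ^*\Psi=q\Psi$. By Lemma \ref{Lchi} we have $\nm G\le q$, and \eqref{contact2} yields $\langle\Delta,G\Delta\rangle\ge g^2q-C\sqrt\mu\,q$.

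\emph{Step 2.} On $\Psi\otimes L^2(\R^3)$ we have $H=\tpi^2-\mu'$ with $\mu'=\mu-B/2\in[0,\mu]$. Let $f_1(e)=f(e-\mu')\one(0\le e<5\mu)$. For $e\ge0$,
\[
f(e-\mu')\ge f_1(e)+(e+\mu)^{-1}-\mu^{-1}\one(e<5\mu).
\]
By Lemma \ref{Lone} and \eqref{IDS},
\[
\langle\Delta,f(H)\Delta\rangle\ge(g^2-C\sqrt\mu)\,\cN[f_1]+\langle v\varphi,\cB v\varphi\rangle-C\sqrt\mu .
\]
We claim that $\cN[f_1]\ge\varrho\ell-C\sqrt\mu$. If $\tau\ge\mu/2$ this is trivial. Otherwise $\mu'\ge3\mu/4$, and for $\tau\le|e-\mu'|\le\mu/2$ we have $\sqrt e\ge\sqrt\mu-2|e-\mu'|/\sqrt\mu$. Integrating over this set gives $\int f_1\sqrt e\,\dd e\ge2\sqrt\mu\,\ell-C\sqrt\mu$. Since $\operatorname{Var}f_1\le C/\tau\le C/B$, Lemma \ref{Lone}(b) proves the claim.

\emph{Step 3.} By \eqref{Heta} we have $\eta\Delta=B\mathfrak c^*\mathfrak d\Delta$. The operator $H$ commutes with $N$, $N'$ and $\eta$, so
\[
\langle\Delta,\eta^2\sigma(H)\Delta\rangle=B^2\langle\Delta,N'\sigma(H)\Delta\rangle\le B\langle\Delta,\tpi^2\sigma(H)\Delta\rangle .
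\]
Since $\tau\ge B$, Eq.~\eqref{IDS} implies $\cN(e+\tau)-\cN(e)\le C\tau\sqrt{e+\tau}$. Summing over intervals of length $\tau$ and using $\Vert V\varphi\Vert_1=g$, we find
\[
\langle\Delta,(T^2+\eta^2)\sigma(H)\Delta\rangle\le g^2\int(T^2+Be)\,\sigma(e-\mu')\,\dd\cN(e)\le C\,\frac{T^2+B\mu}{\tau^2}\sqrt\mu\le C\sqrt\mu .
\]
Inserting the three estimates into \eqref{Llower} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(a)]
For $T\ge\mu$ we have $\Lambda\le C$, so for small $\mu$ the hypothesis implies $T<\mu$. Completing the square gives
\begin{equation}\label{square}
-\Vert v\alpha\Vert^2\le s\re\langle\Delta,\alpha\rangle+\frac{s^2}4\int V\varphi^2 .
\end{equation}
By Lemma \ref{Lfree}(b), the system is superconducting if $\langle\Delta,L_T\Delta\rangle>\int V\varphi^2$. Proposition \ref{PL} and \eqref{g} give
\[
\langle\Delta,L_T\Delta\rangle-\int V\varphi^2\ge g(g\chi-1)-C\sqrt\mu\,(1+\chi)\ge(g-C\sqrt\mu)(g\chi-1)-C\sqrt\mu
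\]
when $g\chi\ge1$. By Lemma \ref{Lchi}, $g\chi-1\ge(C_0-C)/\kappa$. Since $1/\kappa$ is a fixed multiple of $\sqrt\mu$, the right side is positive for large $C_0$ and small $\mu$.
\end{proof}

\section{The Lower Bound and Proof of Theorem \ref{T1}(b)}\label{S5}

\begin{prop}\label{PM}
Let Assumption \ref{A1} hold. For $B\le2\mu$ and $0<T\le\mu$,
\[
vM_Tv\le\cB+\chi\,\pv+C\sqrt\mu\,(1+\chi).
\]
\end{prop}

\begin{proof}
Let $f(\xi)=\max\{|\xi|,\tau\}^{-1}$. If $T\ge2\sqrt{\mu B}$, then $\tau\le2T$, and \eqref{Mbound} gives $M_T\le f(H)$. In this case only Step 1 below is needed. Otherwise $\tau\le4\sqrt{\mu B}$, and \eqref{Mbound} gives
\[
M_T\le f(H)+G_1+G_0,\qquad G_1=M_T\one(B\le\mathsf m<2\tau),\qquad G_0=M_T\one(\mathsf m<B).
\]

\emph{Step 1.} On each eigenspace of $\Pi^2$ we have $H=\tpi^2-\mu'$ with some $\mu'\le\mu$. Let $f_1(e)=f(e-\mu')\one(0\le e<2\mu)$. Then $f(H)\le f_1(\tpi^2)+R$. We have $\sqrt e\le\sqrt\mu+|e-\mu'|/\sqrt\mu$ and $\int f_1\le\int_{-4\mu}^{4\mu}f=2\ell+2$. Also $\operatorname{Var}f_1\le C/B$. Lemma \ref{Lone} therefore gives $\cN[f_1]\le\varrho\ell+C\sqrt\mu$ and
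\[
vf(H)v\le\cB+\varrho\ell\,\pv+C\sqrt\mu\,(1+\varrho\ell).
\]

\emph{Step 2.} We show that $\nm{G_1}\le C\sqrt\mu$. Let $s\ge B$. We use $c_n\le C\int_n^{n+1}x^{-1/2}\dd x$ and substitute $y=\sqrt{2Bx}$ to obtain
\[
\sum_nc_n\int\dd k\;\one(|E_n(k)|\le s)\le\frac C{\sqrt B}\iint_{y>0}\dd k\,\dd y\;\one(|k^2+y^2-\mu|\le2s)\le\frac{Cs}{\sqrt B}.
\]
For each $k'$ there are at most $2s/B$ indices $m$ with $|E_m(k')|\le s$. Since $\sqrt{c_nc_m}\le(c_n+c_m)/2$, we conclude that $\nm{\one(\mathsf m\le s)}\le Cs^2/\sqrt B$. Now $M_T\le2/\mathsf m$. Summing over $s=2^iB\le4\tau$ gives
\[
\nm{G_1}\le\sum_s\frac4s\,\nm{\one(\mathsf m\le s)}\le\frac{C\tau}{\sqrt B}\le C\sqrt\mu .
\]
Hence $\Vert vG_1v\Vert\le C\sqrt\mu$ by Lemma \ref{Lcontact}.

\emph{Step 3.} We have $M_T\le K_T(h_x)^{-1/2}K_T(h_y)^{-1/2}$, so $\nm{G_0}\le q$ by Lemma \ref{Lchi}. Lemma \ref{Lcontact} gives $vG_0v\le q\,\pv+C\sqrt\mu\,q$. Adding the three bounds proves the proposition.
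\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(b)]
If $B\ge2\mu$, then $H\ge\mu$. In this case, and also if $T\ge\mu$, Eq.~\eqref{Mbound} gives $M_T\le\max\{H,\mu\}^{-1}\le R$. By Lemma \ref{Lone} we have $\Vert vM_Tv\Vert<1$ for small $\mu$, and \eqref{normalcrit} applies.

Now let $B\le2\mu$ and $T\le\mu$. By Lemma \ref{Lchi}, $1-g\chi\ge(C_0-C)/\kappa$. The Cauchy--Schwarz inequality and \eqref{g} give $\pv\le g(1-\cB)$. For large $C_0$, Proposition \ref{PM} thus yields
\[
1-vM_Tv\ge(1-g\chi)(1-\cB)-C\sqrt\mu\ge(1-\Vert\cB\Vert)\frac{C_0-C}\kappa-C\sqrt\mu>0 .
\]
Again \eqref{normalcrit} applies.
\end{proof}

\section{The Critical Temperature}\label{S6}

\subsection{Proof of Corollary \ref{C1}}

Since $\Lambda$ decreases in $T$, Theorem \ref{T1} shows that $\Lambda(B,T)\ge\kappa+C_0$ implies $\Tc(B)\ge T$, and that $\Lambda(B,T)\le\kappa-C_0$ implies $\Tc(B)\le T$. Put $L(B)=\frac12\ln(B/\Bcl)$. Then
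\begin{equation}\label{L0}
\Lambda_0-\kappa\le-L(B),\qquad\text{and}\qquad\Lambda_0-\kappa=-L(B)+O(1)\quad\text{if }T\le\sqrt{\mu B}.
\end{equation}
By \eqref{sum}, $\Lambda_1\le C\sqrt{B/\mu}\,\ln(1+B/T)$. If $\mu/2B$ is a positive integer, then $\nu_n=-B$ and $\Lambda_2\le C$. In the following, $x>0$ is fixed.

(a) Here $\nu_n=0$ and $L=L(B)\to\infty$. Take $T=x\,(I(0)c_nB)^2/(16\mu L^2)$. Then $B/T$ is of order $(n+1)^2L^2$, so $\Lambda_1=O(\ln L)$. Since $\Lambda_2=x^{-1/2}L$, we get $\Lambda-\kappa=(x^{-1/2}-1+o(1))L$. The claim follows by taking $x$ on either side of $1$.

(b) Take $\ln(B/T)=x\sqrt{8\mu/\pi B}\,L$. By \eqref{sum} we have $\Lambda_1=(x+o(1))L$, so $\Lambda-\kappa=(x-1+o(1))L$.

(c) The asymptotics of $I$ give $\Lambda=\Sigma(b)\ln(\mu/T)+O(1)$ for $T\le\mu$, and $\Sigma(b)>0$.

(d) Take $T=x\mu/\kappa^2$. Then $\Lambda_0+\Lambda_1=O(\ln\kappa)$ uniformly in $B\le2\mu$. With $b=B/\mu$ we have $\Lambda_2=\kappa c_nb\,I(\nu_n/T)/(4\sqrt x)$. If $n\ge1$, then $c_nb\le\frac14$. If $n=0$, then $\nu_0/T=(1-b)\kappa^2/x$, and $I$ vanishes at infinity. Hence $\sup_B\Lambda=(I_*/(4\sqrt x)+o(1))\kappa$. The threshold is $x=I_*^2/16$, and $I_*^2\mu/(16\kappa^2)=(I_*a\mu/2\pi)^2$.

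(e) Put $L_*=(1-s/6)\kappa$ and note that $\ln n_*=(s/3+o(1))\kappa$. For $n=\lfloor\mu/2B\rfloor\ge1$ we have
\begin{gather*}
L(B)=(1+o(1))L_*+\tfrac12\ln(n_*/n),\qquad \Lambda_1\le C\kappa n^{-1/2},\\
\Lambda_2=\bigl(1+O(n^{-1})\bigr)\frac{I(\nu_n/T)}{I_*}\Bigl(\frac{n_*}n\Bigr)^{3/2}L_* .
\end{gather*}
At $B=\mu/2n$ with $n_0\le n\le n_*+1$ this gives $\Lambda-\kappa\le-(1+o(1))L_*+C\kappa n_0^{-1/2}$. For large $n_0$ the system is therefore normal at the endpoints.

For $n_0\le n\le(1-\varepsilon)n_*$ we have $T/B\to0$ throughout the $n$-th interval. So we can choose $B$ in it with $I(\nu_n/T)=I_*$. With $z=n_*/n\ge(1-\varepsilon)^{-1}$, Eq.~\eqref{L0} gives
\[
\Lambda-\kappa\ge\bigl((1-C/n_0)z^{3/2}-1-o(1)\bigr)L_*-\tfrac12\ln z .
\]
For large $n_0$ this tends to infinity, uniformly in $z$.

Finally, let $n\ge(1+\varepsilon)n_*-1$. Then $\Lambda_1=o(1)$. If $n\le\kappa n_*$, we have $\Lambda-\kappa\le((1+\varepsilon)^{-3/2}-1+o(1))L_*$. If $n\ge\kappa n_*$, we have $\Lambda_2=o(1)$ and $\Lambda-\kappa\le-L(B)+o(1)$. In both cases the system is normal, provided $B\ge C\Bcl$ with $C$ large. \qed

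\subsection{Proof of Theorem \ref{T3}}

Here constants may depend on $B$ and $\mu$. By Proposition \ref{PM} and Lemma \ref{Lchi}, for $T\le\mu$ the norm $\Vert vM_Tv\Vert$ is bounded by $CT^{-1/2}$ if $\mu/B$ is an odd integer, and by $C\ln(2\mu/T)$ otherwise. Since $M_T$ decreases in $T$, the upper bounds on $\Tc(B)$ follow from \eqref{normalcrit}.

For the lower bounds let $n$ be the largest index with $\nu_n\ge0$, and put $k_n=\sqrt{\nu_n}$. Let $u$ be the real, normalized, radial eigenfunction of $\tpi_\perp^2$ in its Landau level $2n$. Define
\[
f(r)=u(r_\perp)\cos(k_nr_3),\qquad \Delta=\Psi\otimes Vf,\qquad \zeta(k)=\int V(r)f(r)u(r_\perp)\e^{-\ii kr_3}\,\dd r,
\]
with $\Psi$ as in Section \ref{S4}. The function $\zeta$ is continuous, and $\zeta(\pm k_n)=\int Vf^2>0$ because $f$ is real analytic. Hence $|\zeta|\ge c$ on a bounded symmetric neighborhood $S$ of $\pm k_n$.

Let $P$ project onto the momenta $k\in S$ in the $n$-th band, and put $\Delta_P=P\Delta\overline P$. Since $w(n,n;0)=c_n$, for every function $\omega\ge0$ we have
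\[
\Tr[\omega(h)\Delta_P\Delta_P^*]\ge\frac{c_n}{2\pi}\int_S\omega(E_n(k))\,|\zeta(k)|^2\,\dd k .
\]
For $P$-states, $\langle\Delta,\alpha\rangle=\langle\Delta_P,\alpha\rangle$. We complete the square as in \eqref{square} and apply Lemma \ref{Lfree}(c) to $s\Delta_P$. This gives, for every $T\ge0$,
\[
\frac4{s^2}F(B,T)\le\frac1\lambda\int Vf^2-c\int_S\frac{\dd k}{K_T(\sqrt{E_n(k)^2+Cs^2})}.
\]
Letting $s\to0$, we see that the system is superconducting if $\lambda\int_SK_T(E_n(k))^{-1}\dd k>C$. The integral is infinite for $T=0$. For small $T$ it is at least $cT^{-1/2}$ if $\nu_n=0$, and at least $c\ln(1/T)$ if $\nu_n>0$. This proves (a) and the lower bounds in (b). \qed

\section{The Free Energy at a Band Edge}\label{S7}

We prove Theorem \ref{T2}. Constants may now depend on $V,n,t,\nu$ and $\cL_1$, and $o(1)$ refers to $B\to0$, uniformly in the state. Note that $\mu$ is of order $B$ and that $\theta^{1/2}=gB/8\pi^2$.

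\subsection{The resonant band}

Choose $0<\delta<\frac12$ such that $2\delta$ is smaller than the spacing of the dual lattice of $\cL_1$ along $e_3$. Let $P$ project onto the momenta $|k|<\delta\sqrt B$ in the $n$-th band, and let $Q=\one(h>\mu)$. Then $PQ=0$ for small $B$. For a state $\Gamma$ we put
\[
\alpha_P=P_xP_y\alpha,\qquad \alpha_Q=Q_xQ_y\alpha,\qquad u=J\alpha_P,\qquad Y=\langle\alpha,M_\theta^{-1}\alpha\rangle .
\]
By the choice of $\delta$, we have $p=0$ on the range of $P_xP_y$. Also $N\le2n$ there. Hence $u(\,\cdot/\sqrt B)\in\mathcal X_n$.

For $\psi\in\mathcal X_n$ and $\Psi=\theta\psi(\sqrt B\,\cdot)$ we have $\langle\Psi,u\rangle=\langle P\Psi\overline P,\alpha_P\rangle$. Lemma \ref{Lfree}(c) and scaling give
\begin{equation}\label{band}
\min_{P\text{-states}}\bigl(\cD(\Gamma)+\re\langle\Psi,u\rangle\bigr)=-\frac{B\theta^{3/2}}{8\pi}\Tr\Phi_B(A_\psi A_\psi^*)=-\frac{\theta^2}{4g}\,4\pi\Tr\Phi_B(A_\psi A_\psi^*).
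\end{equation}
Here $\Phi_B\le\Phi$ is defined as in \eqref{E}, with the $k$-integral restricted to $|k|<\delta\sqrt{B/\theta}$. Since $B/\theta\to\infty$, we have $\Phi_B\to\Phi$ locally uniformly.

\begin{lem}\label{Ldec}
For every state, $Y\le C(\cD(\Gamma)+\theta^2)$ and $\Vert u\Vert^2+\Vert v\alpha_Q\Vert^2\le CY$. Moreover,
\begin{equation}\label{dec}
\Vert v\alpha-u\otimes v-v\alpha_Q\Vert^2\le o(1)\,Y .
\end{equation}
\end{lem}

\begin{proof}
We have $K_\theta(E)\le|E|+2\theta\le3K_T(E)+2\theta\,\one(|E|\le\theta)$. Also $\alpha\alpha^*\le1$ and $\Tr\one(|h|\le\theta)\le CB\theta^{1/2}\le C\theta$. The first bound thus follows from Lemma \ref{Lfree}(a).

Write $\alpha=M_\theta^{1/2}\beta$, so that $\Vert\beta\Vert^2=Y$. Since $\nm{M_\theta P_xP_y}\le CB\theta^{-1/2}\le C$, Lemma \ref{Lcontact} gives
\[
\Vert u\Vert^2\le CY,\qquad\Vert v\alpha_P-u\otimes v\Vert^2\le C\mu Y .
\]
At any temperature $T'\ge0$, Eq.~\eqref{Mbound} gives $M_{T'}Q_xQ_y\le R$. By Lemma \ref{Lone},
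\begin{equation}\label{high}
vM_{T'}Q_xQ_yv\le\cB+C\sqrt\mu .
\end{equation}
In particular, $\Vert v\alpha_Q\Vert^2\le CY$.

With $Q'=1-Q$, the remaining part of $\alpha$ corresponds to the projection
\[
1-P_xP_y-Q_xQ_y=Q_x'Q_y+Q_xQ_y'+Z,\qquad Z=Q_x'Q_y'-P_xP_y .
\]
At fixed $y$, the operator $vQ_x'v$ has trace $\Vert V\Vert_1\Tr Q'$. Hence
\begin{equation}\label{low}
\Vert vQ_x'v\Vert=\Vert vQ_y'v\Vert\le C\mu^{3/2}.
\end{equation}
Since $M_\theta Q_x'Q_y\le2Q_x'/\mu$, we get $\Vert vM_\theta Q_x'Q_yv\Vert\le C\sqrt\mu$, and likewise with $x$ and $y$ exchanged.

Finally, $M_\theta Z\le2Q_x'Q_y'\bigl((1-P_x)/K_\theta(h_x)+(1-P_y)/K_\theta(h_y)\bigr)$. Only boundedly many bands meet the range of $Q'$. For each of them, the integral of $1/K_\theta(E_m(k))$ over the momenta in the range of $Q'-P$ is at most $CB^{-1/2}\ln(B/\theta)$. Thus $\nm{M_\theta Z}\le C\sqrt B\,|\ln B|$, and Lemma \ref{Lcontact} completes the proof of \eqref{dec}.
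\end{proof}

\subsection{The lower bound}

Let $\Gamma_P$ be the $P$-state that has the same compression to the range of $P\oplus\overline P$ as $\Gamma$, and define $\Gamma_Q$ in the same way. The functional $\cD$ is invariant under conjugation with $U\oplus\overline U$ for $U=\pm P\pm Q\pm(1-P-Q)$. Averaging over the signs makes $\Gamma$ block diagonal. Convexity and Lemma \ref{Lfree}(a) therefore give
\[
\cD(\Gamma)\ge\cD(\Gamma_P)+\cD(\Gamma_Q)\ge\cD(\Gamma_P)+\langle\alpha_Q,M_T^{-1}\alpha_Q\rangle .
\]
Put $f=u\otimes v+v\alpha_Q$. By Lemma \ref{Ldec}, $\Vert f\Vert^2\le CY$ and $\Vert v\alpha\Vert^2\le\Vert f\Vert^2+o(1)Y$. By \eqref{high},
\[
\langle\alpha_Q,M_T^{-1}\alpha_Q\rangle\ge2\re\langle f,v\alpha_Q\rangle-\langle f,(\cB+C\sqrt\mu)f\rangle .
\]
We insert $v\alpha_Q=f-u\otimes v$ and complete the square with the help of \eqref{g}. The result is
\begin{equation}\label{LB}
\cD(\Gamma)-\Vert v\alpha\Vert^2\ge\cD(\Gamma_P)-g\Vert u\Vert^2+(1-\Vert\cB\Vert)\Vert f-u\otimes v\varphi\Vert^2-o(1)\bigl(\cD(\Gamma)+\theta^2\bigr).
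\end{equation}
Define $\psi\in\mathcal X_n$ by $\Psi=\theta\psi(\sqrt B\,\cdot)=-2gu$. Then $-g\Vert u\Vert^2=\re\langle\Psi,u\rangle+\Vert\Psi\Vert^2/4g$, and \eqref{band} gives
\begin{equation}\label{LB2}
\cD(\Gamma_P)-g\Vert u\Vert^2\ge\frac{\theta^2}{4g}\,\cE(\psi).
\end{equation}

To control the error in \eqref{LB}, fix $\varepsilon>0$ with $(1+\varepsilon)\Vert\cB\Vert<1$. We repeat the argument with $(1+\varepsilon)V$ in place of $V$, keeping $\theta$, $\mu$ and $T$ unchanged. On the right side of \eqref{LB2} this only changes the positive coefficient of $\Vert\psi\Vert_2^2$. Since $\Phi$ is sublinear, we obtain
\[
\cD(\Gamma)-(1+\varepsilon)\Vert v\alpha\Vert^2\ge-C\theta^2-o(1)\,\cD(\Gamma).
\]
The left side equals $(1+\varepsilon)(\cF(\Gamma)-\cF(\Gamma_0))-\varepsilon\cD(\Gamma)$. Hence $\cF(\Gamma)-\cF(\Gamma_0)\le\theta^2$ implies $\cD(\Gamma)\le C\theta^2$. For such states, \eqref{dec}, \eqref{LB} and \eqref{LB2} yield
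\begin{equation}\label{LB3}
\cF(\Gamma)-\cF(\Gamma_0)\ge\frac{\theta^2}{4g}\,\cE(\psi)+c\,\Vert v\alpha-u\otimes v\varphi\Vert^2-o(\theta^2).
\end{equation}
This proves the lower bound in \eqref{FE}.

\subsection{The upper bound}

Let $\psi$ minimize $\cE$. Let $\Gamma_P$ attain the minimum in \eqref{band}, and put $u=J\alpha_P$. Since $-g\Vert u\Vert^2\le\re\langle\Psi,u\rangle+\Vert\Psi\Vert^2/4g$,
\begin{equation}\label{UB}
\cD(\Gamma_P)-g\Vert u\Vert^2\le\frac{\theta^2}{4g}\bigl(\min\cE+o(1)\bigr).
\end{equation}
We also have $\cD(\Gamma_P)\le\Vert\Psi\Vert\Vert u\Vert\le C\theta(\cD(\Gamma_P)+\theta^2)^{1/2}$ by Lemma \ref{Ldec}. Hence $\cD(\Gamma_P)\le C\theta^2$, $\Vert u\Vert\le C\theta$ and $\Vert v\alpha_P-u\otimes v\Vert=o(\theta)$. As $\mathcal X_n$ is finite-dimensional, also $\sup|u|\le C\theta$.

We add the short-distance correlations in the range of $Q$. Let $\Xi=u\otimes V\varphi$ and
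\[
\alpha_Q=Q_xQ_yH^{-1}\Xi=2\int_0^\infty\e^{-sh}Q\,\Xi\,\overline Q\e^{-s\overline h}\,\dd s .
\]
This kernel is symmetric. By the Schur test, $\Xi$ has operator norm at most $C\theta$, so $\alpha_Q$ has operator norm at most $C\theta/\mu=o(1)$. Put $\gamma_Q=\frac12(1-\sqrt{1-4\alpha_Q\alpha_Q^*})$. Then $\gamma_Q\le(1+o(1))\alpha_Q\alpha_Q^*$, and $(\gamma_Q,\alpha_Q)$ defines a projection on the range of $Q\oplus\overline Q$. Let $\Gamma$ agree with this projection there and with $\Gamma_P$ on the complement.

The free energy of $\Gamma_0$ on the range of $Q$ is $-T\Tr[Q\ln(1+\e^{-h/T})]=O(\e^{-c/B})$, and it vanishes for $T=0$. Let $e_Q=\langle\Xi,\alpha_Q\rangle=\langle\alpha_Q,H\alpha_Q\rangle$. Since $Q_xQ_yH^{-1}\le R$, we have $e_Q\le C\theta^2$. Therefore
\[
\cD(\Gamma)\le\cD(\Gamma_P)+e_Q+o(\theta^2).
\]
Next, $H+2\mu\ge\mu$ implies $Q_xQ_yH^{-1}\ge(H+2\mu)^{-1}-\mu^{-1}(Q_x'+Q_y')$. The function $u$ lies in the spectral subspace $\Pi^2\le CB$. Lemma \ref{Lone}(a) and \eqref{low} thus give
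\[
e_Q\ge\langle v\varphi,\cB v\varphi\rangle\Vert u\Vert^2-o(\theta^2).
\]
Finally, by \eqref{g},
\begin{align*}
-\Vert v\alpha\Vert^2&\le\Vert u\otimes v\varphi\Vert^2-2\re\langle u\otimes v\varphi,v\alpha_P+v\alpha_Q\rangle\\
&=\bigl(\langle v\varphi,\cB v\varphi\rangle-g\bigr)\Vert u\Vert^2-2e_Q+o(\theta^2).
\end{align*}
Together these bounds give $\cF(\Gamma)-\cF(\Gamma_0)\le\cD(\Gamma_P)-g\Vert u\Vert^2+o(\theta^2)$. In view of \eqref{UB}, this completes the proof of \eqref{FE}.

If $\Gamma$ is an approximate minimizer, \eqref{FE} and \eqref{LB3} show that $\Vert v\alpha-u\otimes v\varphi\Vert=o(\theta)$ and $\cE(\psi)\to\min\cE$, where $u=-\frac\theta{2g}\psi(\sqrt B\,\cdot)$. Since $\cE$ is continuous and coercive on a finite-dimensional space, the distance of $\psi$ to the set of minimizers tends to zero. This set is invariant under $\psi\mapsto-\psi$, and \eqref{structure} follows. \qed

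\appendix

\section{An Inequality for Pair Amplitudes}\label{App}

We prove Lemma \ref{Lw}. It is a bound on Wigner $d$-functions, or equivalently on Jacobi polynomials. Uniform bounds of this type can be found in \cite{HaSc,BL}. We need a specific constant and give a direct proof. The idea of comparing the maxima of consecutive functions comes from the work of Sz\'asz \cite{Sz} and Indritz \cite{In} on Hermite functions.

\begin{lem}\label{Lsz}
Let $\sigma>0$, and let $W\in C^1(0,\pi)$ be increasing with range $\R$. Suppose that the real functions $u,z$ tend to zero at $0$ and $\pi$ and solve
\begin{equation}\label{dirac}
u'=\sigma(z-Wu),\qquad z'=\sigma(Wz-u).
\end{equation}
Then $\max|u|\le\max|z|$.
\end{lem}

\begin{proof}
We may assume that the solution is nontrivial, so that $u^2+z^2>0$. We have
\[
(u^2-z^2)'=2\sigma\bigl(2uz-W(u^2+z^2)\bigr),\qquad(uz)'=\sigma(z^2-u^2).
\]
The first identity and the boundary values show that $u^2>z^2$ wherever $|W|\ge1$. At a zero of $u^2-z^2$ its derivative is $4\sigma u^2(\operatorname{sgn}(uz)-W)$, which is nonzero and has the sign of $uz$. Hence the zeros are simple, and on each component of $\{z^2>u^2\}$ the ratio $u/z$ passes from $-1$ to $1$. By the second identity, this set is not empty.

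Let $|u|$ attain its maximum at $x_0$. We may assume $|z(x_0)|<|u(x_0)|$. The component $I_0$ of $\{u^2>z^2\}$ containing $x_0$ shares an endpoint $x_1$ with a component $I_1$ of $\{z^2>u^2\}$. Put $W_1=W(x_1)\in(-1,1)$ and $\phi=u^2+z^2-2W_1uz$. Then
\[
\phi'=2\sigma(W-W_1)(z^2-u^2).
\]
Both factors change sign at $x_1$. Thus $\phi$ is monotone on $I_0\cup\{x_1\}\cup I_1$ and increases in the direction from $I_0$ to $I_1$. Choose $x_2\in I_1$ with $u(x_2)=W_1z(x_2)$. Then
\[
(1-W_1^2)\,z(x_2)^2=\phi(x_2)\ge\phi(x_0)\ge(1-W_1^2)\,u(x_0)^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lw}]
The states with $n_x+n_y=n+m$ carry the spin-$j$ representation of $SU(2)$ with $j=(n+m)/2$, in which $S_3=(n_x-n_y)/2$ and $S_1=(N-N')/2$. In the standard eigenbasis of $S_3$ let $d_{l,l'}(x)=\langle l|\e^{-\ii xS_2}|l'\rangle$. These functions are real, and
\[
w(n,m;N)=d_{l,l'}(\pi/2)^2,\qquad l=(n-m)/2,\quad l'=N-j .
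\]
The right side is unchanged if $l$ and $l'$ are exchanged, or if one of them changes sign. The ratio $c_{i+1}/c_i=(2i+1)/(2i+2)$ increases in $i$, so $c_{j+l}c_{j-l}$ increases in $|l|$. It therefore suffices to treat $0\le l\le l'$.

\emph{Step 1.} Let $0\le l\le l'<j$. We have $\e^{\ii xS_2}S_3\e^{-\ii xS_2}=S_3\cos x-S_1\sin x$. Together with the action of $S_1\pm\ii S_2$ this gives, for $\sigma=\sqrt{(j-l')(j+l'+1)}$,
\[
\sigma d_{l,l'+1}=\frac{l'\cos x-l}{\sin x}\,d_{l,l'}-d_{l,l'}',\qquad
\sigma d_{l,l'}=\frac{(l'+1)\cos x-l}{\sin x}\,d_{l,l'+1}+d_{l,l'+1}' .
\]
Hence $u=\sqrt{\sin x}\,d_{l,l'}$ and $z=-\sqrt{\sin x}\,d_{l,l'+1}$ solve \eqref{dirac} with
\[
W(x)=\frac{l-(l'+\frac12)\cos x}{\sigma\sin x}.
\]
Since $l'+\frac12>l\ge0$, this function is increasing with range $\R$. By Lemma \ref{Lsz}, the maximum of $\sin x\;d_{l,l'}(x)^2$ increases with $l'$ for $l'\ge l$.

\emph{Step 2.} We have $d_{l,j}(x)^2=\binom{n+m}ny^n(1-y)^m$ with $y=\cos^2(x/2)$, and $\sin x=2\sqrt{y(1-y)}$. Step 1 and maximization over $y$ give
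\[
w(n,m;N)\le b(n,m):=2\binom{n+m}n\frac{(n+\frac12)^{n+1/2}(m+\frac12)^{m+1/2}}{(n+m+1)^{n+m+1}} .
\]
Extend $b$ and $c_x=\Gamma(x+\frac12)/(\sqrt\pi\,\Gamma(x+1))$ to real arguments with the Gamma function. The duplication formula gives $b(x,x)=c_x$. Up to a function of $n+m$, the logarithm of $b(n,m)/\sqrt{c_nc_m}$ equals $f(n)+f(m)$, where
\[
f(x)=(x+\tfrac12)\ln(x+\tfrac12)-\tfrac12\ln\Gamma(2x+1).
\]
Since $(\ln\Gamma)''(y)=\sum_{i\ge0}(y+i)^{-2}>1/y$, we have $f''(x)=\frac2{2x+1}-2(\ln\Gamma)''(2x+1)<0$. At fixed $n+m$ the ratio $b(n,m)/\sqrt{c_nc_m}$ is therefore largest for $n=m$, where it equals $1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} Q.-F. Bai and Y.-T. Li. The Erd\'elyi--Magnus--Nevai and Krasikov conjectures for Jacobi polynomials. arXiv:2608.30304 (2026).

\bibitem{BCS} J. Bardeen, L. N. Cooper and J. R. Schrieffer. Theory of superconductivity. \emph{Phys. Rev.} \textbf{108} (1957), 1175--1204.

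\bibitem{DHM1} A. Deuchert, C. Hainzl and M. Maier. Microscopic derivation of Ginzburg--Landau theory and the BCS critical temperature shift in a weak homogeneous magnetic field. \emph{Probab. Math. Phys.} \textbf{4} (2023). Numbers of statements refer to arXiv:2105.05623.

\bibitem{DHM2} A. Deuchert, C. Hainzl and M. Maier. Microscopic derivation of Ginzburg--Landau theory and the BCS critical temperature shift in general external fields. \emph{Calc. Var. Partial Differential Equations} \textbf{62} (2023), 203.

\bibitem{FHL} R. L. Frank, C. Hainzl and E. Langmann. The BCS critical temperature in a weak homogeneous magnetic field. \emph{J. Spectr. Theory} \textbf{9} (2019), 1005--1062.

\bibitem{FHO} R. L. Frank, C. Hainzl and D. H. Ou Yang. From Bogoliubov--de Gennes to Ginzburg--Landau: critical points near $T_{\mathrm c}$ in the non-magnetic case. arXiv:2605.26008 (2026).

\bibitem{FHSS1} R. L. Frank, C. Hainzl, R. Seiringer and J. P. Solovej. Microscopic derivation of Ginzburg--Landau theory. \emph{J. Amer. Math. Soc.} \textbf{25} (2012), 667--713.

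\bibitem{FHSS2} R. L. Frank, C. Hainzl, R. Seiringer and J. P. Solovej. The external field dependence of the BCS critical temperature. \emph{Comm. Math. Phys.} \textbf{342} (2016), 189--216.

\bibitem{GG} L. W. Gruenberg and L. Gunther. Effect of orbital quantization on the critical field of type-II superconductors. \emph{Phys. Rev.} \textbf{176} (1968), 606.

\bibitem{HaSc} U. Haagerup and H. Schlichtkrull. Inequalities for Jacobi polynomials. \emph{Ramanujan J.} \textbf{33} (2014), 227--246.

\bibitem{HS} C. Hainzl and R. Seiringer. The BCS critical temperature for potentials with negative scattering length. \emph{Lett. Math. Phys.} \textbf{84} (2008), 99--107.

\bibitem{HW} E. Helfand and N. R. Werthamer. Temperature and purity dependence of the superconducting critical field, $H_{c2}$. II. \emph{Phys. Rev.} \textbf{147} (1966), 288.

\bibitem{In} J. Indritz. An inequality for Hermite polynomials. \emph{Proc. Amer. Math. Soc.} \textbf{12} (1961), 981--983.

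\bibitem{MAN} A. H. MacDonald, H. Akera and M. R. Norman. Landau quantization and particle-particle ladder sums in a magnetic field. \emph{Phys. Rev. B} \textbf{45} (1992), 10147.

\bibitem{MC} G. M\"oller and N. R. Cooper. Density waves and supersolidity in rapidly rotating atomic Fermi gases. \emph{Phys. Rev. Lett.} \textbf{99} (2007), 190409. arXiv:0704.3859.

\bibitem{RT} M. Rasolt and Z. Te\v{s}anovi\'c. Theoretical aspects of superconductivity in very high magnetic fields. \emph{Rev. Mod. Phys.} \textbf{64} (1992), 709.

\bibitem{RSK} C. T. Rieck, K. Scharnberg and R. A. Klemm. \emph{Physica C} \textbf{170} (1990), 195.

\bibitem{Roos} B. Roos. Linear criterion for an upper bound on the Bardeen--Cooper--Schrieffer critical temperature. arXiv:2407.00796 (2024).

\bibitem{Sz} O. Sz\'asz. On the relative extrema of the Hermite orthogonal functions. \emph{J. Indian Math. Soc.} \textbf{15} (1951), 129--134.

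\bibitem{TRX} Z. Te\v{s}anovi\'c, M. Rasolt and L. Xing. Quantum limit of a flux lattice: superconductivity and magnetic field in a new relationship. \emph{Phys. Rev. Lett.} \textbf{63} (1989), 2425.

\end{thebibliography}

\end{document}
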